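\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{example*}{Example}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bQ}{\mathbf Q}

\begin{document}

\title{Sharp entropy bounds in the cusp for diagonal flows on arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

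\begin{abstract}
For any one-parameter diagonal flow on a non-compact irreducible arithmetic quotient $G/\Gamma$, we find the optimal bound on entropy in terms of the mass given to the different regions of the cusp. The possible limiting distributions of mass are described by closed piecewise linear paths in a Weyl chamber, and the bound is attained for each of them. We deduce a closed formula for the entropy in the cusp of every such quotient, and prove Mor's conjecture that the Borel region of $\SL_d(\R)/\SL_d(\Z)$ carries exactly half of the maximal entropy. We also show that bounds obtained from linear functionals are not sharp for every parabolic subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}
Invariant measures of a diagonal flow on a non-compact homogeneous space may escape to infinity and take entropy with them. The amount was bounded by Einsiedler, Lindenstrauss, Michel and Venkatesh for $\SL_2(\R)/\SL_2(\Z)$ \cite{ELMV}, by Einsiedler, Kadyrov and Pohl in real rank one \cite{EKP} (see \cite{KP} for sharpness), and by Kadyrov for Hilbert modular spaces \cite{Kad}. Flows with two eigenvalues on $\SL_d(\R)/\SL_d(\Z)$ were treated in \cite{EK,KKLM}.

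The closest work is that of Mor \cite{M1}. For any diagonal flow on $\SL_d(\R)/\SL_d(\Z)$, he bounds entropy by a sum of contributions from the cusp regions of the parabolic subgroups, corrected by an arbitrary linear functional. In \cite{M2} he optimizes the functional for the whole cusp, for the maximal parabolic subgroups and for the Borel subgroup. Sharpness of these three bounds is announced in \cite[Theorem 1.6]{M1}, in the Borel case only when the eigenvalues are simple or take two values. The general Borel case is conjectured in \cite[Remark 1.7]{M1}.

A related line of work is the parametric geometry of numbers, which describes trajectories of lattices by piecewise linear \emph{templates}. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} used these to compute Hausdorff dimensions. Solan \cite{So} extended this to all diagonal flows on $\SL_d(\R)/\SL_d(\Z)$, with respect to the expansion metric. See also de Saxc\'e \cite{Sa} for diagonal orbits on arithmetic quotients.

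In this paper we replace the linear functional by the exact constraint that the masses of the cusp regions satisfy, and prove that the resulting bound is always attained. We do so for arithmetic quotients of every type. Our templates are a root-theoretic version of Solan's, and their turning rule resembles that of the Hecke paths of Kapovich and Millson \cite{KaM}. The proofs do not use the results of \cite{M1,M2,So}.

\subsection{Settings}
Let $\mathbf G$ be a simply connected, almost $\Q$-simple group of $\Q$-rank $r\ge1$. Let $G=\mathbf G(\R)$, let $\Gamma<\mathbf G(\Q)$ be arithmetic, and put $X=G/\Gamma$. By Margulis' arithmeticity theorem, up to finite covers this includes all irreducible non-uniform lattices in higher rank.

Let $\fa_0\subseteq\fa$ be the Lie algebras of a maximal $\Q$-split torus and of a maximal $\R$-split torus containing it. Let $K$ be a maximal compact subgroup whose Cartan involution $\vartheta$ is $-1$ on $\fa$. Write $\Phi$ and $W$ for the roots and Weyl group of $\fa$, and $W_0$ for the Weyl group of $\fa_0$. Sums over roots are always taken with multiplicity. Fix compatible positive systems, and let $\psi_1,\dots,\psi_r$ be the simple roots of $\fa_0$.

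Let $\mathcal P$ be the set of real loci of the standard $\Q$-parabolic subgroups, with minimal element $P_0$. For $P\in\mathcal P$ write $P=L_PN_P$ and $L_P=M_PA_P$ for the rational Langlands decomposition. Let $W_P\le W$ be the Weyl group of $L_P$, and let $\pi_P$ be the orthogonal projection from $\fa$ to $\fa_P=\operatorname{Lie}A_P$. Put
\[I(P)=\{i:\psi_i|_{\fa_P}\ne0\},\qquad \fa_P^+=\{H\in\fa_P:\psi_i(H)>0\text{ for }i\in I(P)\}.\]
The closed chamber of $\fa_0$ is $\fC=\bigsqcup_P\fa_P^+$. The maximal subgroup with $I(P)=\{i\}$ is denoted by $P_i$.

The flow is $a_t=\exp(t\alpha)$, where $0\neq\alpha\in\fa$ is dominant, and $a=a_1$. For a subgroup $S$ normalized by $\exp\fa$ and for $\beta\in\fa$, let $h(S,\beta)$ be the sum of the positive eigenvalues of $\operatorname{ad}\beta$ on $\operatorname{Lie}S$. Put $h_G=h(G,\alpha)$.

A \emph{label} is a pair $\sigma=(P,[\beta])$, where $P\in\mathcal P$ and $[\beta]$ is a $W_P$-orbit in $W\alpha$. These are the parabolic subgroups with orientation of \cite{M1}. Let $\Sigma$ be the set of labels, and let $\sigma_G$ be the only label with $P=G$. For $\sigma=(P,[\beta])$ and $m\in\R^\Sigma$, put
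\[h(\sigma)=h(P,\beta),\qquad\pi(\sigma)=\pi_P\beta,\qquad h(m)=\sum_{\sigma}m(\sigma)h(\sigma).\]

\subsection{Cusp regions and templates}
The reductive Borel--Serre compactification is a compact $G$-space $\overline X=\bigsqcup_{P\in\mathcal P}e(P)$ with $e(G)=X$. There are equivariant maps $\xi:e(P)\to G/P$ (see \S\ref{sec:cusp}). The fixed points of the flow in $G/P$ form components $F(\sigma)$, indexed by the labels $\sigma=(P,[\beta])$. We put $e(\sigma)=\xi^{-1}F(\sigma)$. Every $a$-invariant probability measure $\nu$ on $\overline X$ is carried by the sets $e(\sigma)$ (see \S\ref{sec:flags}), and so it defines a probability vector
\[m_\nu(\sigma)=\nu(e(\sigma)).\]

\begin{definition}
A \emph{move at} $H\in\fa_0$ replaces $\beta\in W\alpha$ by its reflection $s_\gamma\beta$ in a root $\gamma\in\Phi$ with $\gamma(H)\gamma(\beta)\le0$.

A \emph{template} is a continuous path $H:[t_0,t_n]\to\fC$, together with times $t_0<\dots<t_n$ and elements $\beta_j\in W\alpha$, satisfying the following.
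\begin{enumerate}
\item On the piece $(t_{j-1},t_j)$ the path lies in a single face $\fa_P^+$ and has velocity $-\pi_P\beta_j$. The label of this piece is $(P,[\beta_j])$.
\item $\beta_{j+1}$ is obtained from $\beta_j$ by finitely many moves at $H(t_j)$.
\end{enumerate}
A \emph{loop} is a template which starts and ends at $0$. Its \emph{distribution} is the vector of the proportions of time spent in each label. We let $\cR\subset\R^\Sigma$ be the closure of the set of distributions of loops.
\end{definition}

Loops can be rescaled and concatenated, so $\cR$ is compact and convex. Since a loop returns to its starting point,
\begin{equation}\label{eq:balance}
\sum_\sigma m(\sigma)\pi(\sigma)=0\qquad\text{for all }m\in\cR.
\end{equation}

\subsection{Results}
We first state the bound before passing to a limit.

\begin{theorem}\label{thm:finite}
For every $\epsilon>0$ there is a continuous partition of unity $(\chi_\sigma)_{\sigma\in\Sigma}$ on $\overline X$, with $\operatorname{supp}\chi_{(P,[\beta])}\cap e(Q)=\emptyset$ whenever $P\not\subseteq Q$, such that the following holds. For every $a$-invariant probability measure $\mu$ on $X$, the vector $m=(\int\chi_\sigma\,d\mu)_\sigma$ satisfies
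\[h_\mu(a)\le h(m)+\epsilon\qquad\text{and}\qquad\operatorname{dist}(m,\cR)\le\epsilon.\]
\end{theorem}

By \eqref{eq:balance}, for any $\phi\in\fa_0^*$ we may replace $h(\sigma)$ here by $h(\sigma)-\phi(\pi(\sigma))$, at a cost of $O(\|\phi\|\epsilon)$. Assigning each point $x$ to a label which maximizes this quantity among those with $\chi_\sigma(x)>0$ gives the inequality of \cite[Theorem 1.1]{M1}, now for every $G/\Gamma$. Unlike the cover in \cite{M1}, ours depends on $a$ and is not explicit.

The next theorem is our main result. It shows that neither the set $\cR$ nor the function $h(m)$ can be improved. It also takes into account the entropy of the limit measure.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Let $\mu_n$ be $a$-invariant probability measures on $X$ which converge to $\nu$ on $\overline X$. Then $m_\nu\in\cR$, and
\[\limsup_{n\to\infty}h_{\mu_n}(a)\le h_\nu(a)+\sum_{\sigma=(P,[\beta])}m_\nu(\sigma)\,h(N_P,\beta)\le h(m_\nu).\]
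\item For every $m\in\cR$ there is such a sequence with $m_\nu=m$ and $h_{\mu_n}(a)\to h(m)$.
\end{enumerate}
\end{theorem}

Following \cite{M1}, let $h_\infty(a)$ be the supremum of $\limsup h_{\mu_n}(a)$ over sequences whose limit $\nu$ has $\nu(X)=0$. Let $h_{\infty,P}(a)$ be the same supremum over sequences with $\nu(e(P))=1$. Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:var}
\begin{aligned}
h_\infty(a)&=\max\{h(m):m\in\cR,\ m(\sigma_G)=0\},\\
h_{\infty,P}(a)&=\max\{h(m):m\in\cR\text{ is supported on labels }(P,\cdot)\}.
\end{aligned}
\end{equation}

\begin{corollary}\label{cor:escape}
If $a$-invariant probability measures $\mu_n$ converge vaguely on $X$ to $\mu$, then
\[\limsup_{n\to\infty} h_{\mu_n}(a)\le\mu(X)\,h_{\mu/\mu(X)}(a)+(1-\mu(X))\,h_\infty(a),\]
where the first term is $0$ if $\mu=0$. For every $a$-invariant $\mu$ with $\mu(X)\le1$, equality holds for some sequence.
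\end{corollary}

We now evaluate \eqref{eq:var}. The best bound that a linear functional gives for $h_{\infty,P}(a)$ is
\[b_P(a)=\min_{\phi\in\fa_P^*}\ \max_{\beta\in W\alpha}\big(h(P,\beta)-\phi(\pi_P\beta)\big).\]
Two elements $P,P'\in\mathcal P$ are \emph{associate} if $\fa_P$ and $\fa_{P'}$ are $W_0$-conjugate.

\begin{theorem}\label{thm:P}
Suppose that $P$ is maximal, or that no other element of $\mathcal P$ is associate to $P$. Then $h_{\infty,P}(a)=b_P(a)$. In particular,
\[h_{\infty,P_0}(a)=\tfrac12h_G+\tfrac12\max_{\beta\in W\alpha}h(L_{P_0},\beta).\]
\end{theorem}

For $\SL_d$ the group $L_{P_0}$ is a torus, so the last value is $\frac12h_G$ for every $a$. This is the conjecture in \cite[Remark 1.7]{M1}.

\begin{theorem}\label{thm:cusp}
For every $X$ and $a$,
\[h_\infty(a)=\max_{1\le i\le r}b_{P_i}(a).\]
If $-1\in W_0$, this equals $\frac12h_G+\frac12\max_{i,\beta}h(L_{P_i},\beta)$.
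\end{theorem}

For $\SL_d$, the computation in \cite{M2} identifies this value with $h_G-\sum_i\alpha_i^+$. Finally, some hypothesis on $P$ is necessary in Theorem~\ref{thm:P}. For general $P$ we have the variational formula \eqref{eq:var}, but no closed one.

\begin{theorem}\label{thm:example}
Let $X=\SL_6(\R)/\SL_6(\Z)$ and $\alpha=\operatorname{diag}(4,2,1,-1,-3,-3)$. Let $P$ and $P'$ have block sizes $(1,2,1,2)$ and $(1,1,2,2)$. Then
\[h_{\infty,P}(a)<b_P(a)=32=h_{\infty,P'}(a).\]
\end{theorem}

\begin{example*}
Let $\mathbf G=\SL_d$, and play billiards in the simplex $\{H\in\fC:H_1-H_d\le1\}$ with initial velocity $-\alpha$. A reflection in a wall of $\fC$ is a move, because its root vanishes there. A reflection in the remaining wall is also a move, because it turns the path towards the origin. So a generic billiard trajectory is a bounded template which spends almost all its time in the open chamber. This is the reason behind the Borel case of Theorem~\ref{thm:P}.
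\end{example*}

\section{Flags}\label{sec:flags}
Fix a right-invariant, left $K$-invariant Riemannian metric $d$ on $G$, and let $B_\delta$ be the $\delta$-ball at the identity. Let $U$, $U^-$ and $Z$ be the expanding subgroup, the contracting subgroup and the centralizer of $a$. The exterior powers of $\mathfrak g$ carry the Euclidean norms defined by $\vartheta$.

We recall the following from \cite{DKV}. For $\sigma=(P,[\beta])$ with $\beta=w^{-1}\alpha$, put $F(\sigma)=ZwP/P$. These sets are compact and disjoint, and together they form the fixed set of the flow in $G/P$. Each point of $F(\sigma)$ has the form $kP$ with $k\in K$ and $\Ad(k^{-1})\alpha=\beta$. Every trajectory in $G/P$ converges in both directions, and those which converge backwards to $F(\sigma)$ fill $ZUwP/P$.

For $y\in G/P$, let $v_y$ be a unit vector spanning the top exterior power of the nilradical of the stabilizer of $y$. The function $t\mapsto\log\|a_tv_y\|$ has positive second derivative unless $y$ is fixed. So its derivative $f(y)$ at $t=0$ is a continuous function which increases strictly along non-constant trajectories. It is constant on each $F(\sigma)$. In particular, an $a$-invariant probability measure on $G/P$ is carried by the fixed set.

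Let $\omega_i$ be the sum of the roots in $N_{P_i}$. It is the differential of a rational character of $P_i$. Hence $\omega_i\circ\pi_P=\omega_i$ for $i\in I(P)$, and these $\omega_i$ form a basis of $\fa_P^*$.

Fix $\epsilon_0>0$ so small that the sets $\overline{B_{\epsilon_0}}F(\sigma)$ are disjoint. We say that $y\in G/P$ has \emph{orientation} $[\beta]$ if $y\in B_{\epsilon_0}F(P,[\beta])$. Orientations are compatible with the projections $G/P\to G/Q$.

\begin{lemma}\label{lem:flag}
If $\epsilon_0$ is small enough, there is $\Lambda>0$ such that the following hold for all $P\in\mathcal P$ and $y\in G/P$.
\begin{enumerate}
\item The set of times at which $a_ty$ has no orientation has measure less than $\Lambda$.
\item If $P=P_i$ and $y$ has orientation $[\beta]$, then the component of $v_y$ in the $\omega_i(\beta)$-eigenspace of $\alpha$ is longer than every other component.
\item If $y$ has orientation $[\beta]$ and $a_ty$ has orientation $[\beta']$ for some $t\ge0$, then $\beta'$ is obtained from $\beta$ by moves at any $H\in\fa_P^+$.
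\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because $f$ is bounded, and its derivative along the flow is bounded below on the compact set of points without orientation. Item (2) follows by continuity from the case $y\in F(P,[\beta])$.

For (3), suppose first that a trajectory runs from $F(P,[\beta])$ to $F(P,[\beta'])$. Its forward limit lies in the closure of $ZUwP/P$, which is a union of Bruhat cells. By the closure relations \cite{BT2,DKV}, after changing representatives, $\beta'=w'^{-1}\alpha$ with $w'\le w$ in the Bruhat order. This order is generated by the steps $w\mapsto ws_\gamma$ with $\gamma>0$ and $w\gamma<0$. For such a step $\gamma(w^{-1}\alpha)\le0$, so it is a move at every point of $\fC$. Changing $\beta$ within its $W_P$-orbit is a sequence of moves at every point of $\fa_P$.

It remains to show that if $y_n\to F(\sigma)$ and $a_{t_n}y_n\to F(\sigma')$, with $t_n\ge0$ and $\sigma\ne\sigma'$, then a chain of trajectories leads from $F(\sigma)$ to $F(\sigma')$. Let $s_n$ be the first exit time of $y_n$ from a small closed neighborhood of $F(\sigma)$, and pass to a limit $y$ of $a_{s_n}y_n$. As $s_n\to\infty$, the trajectory of $y$ runs from $F(\sigma)$ to some $F(\sigma'')$, on which $f$ is larger. Also $t_n-s_n\to\infty$, so there are $s_n'\in(s_n,t_n)$ with $a_{s_n'}y_n\to F(\sigma'')$. Repeat the argument from $\sigma''$. The process ends because $f$ increases.
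\end{proof}

\section{The structure of the cusp}\label{sec:cusp}

\subsection{Heights}
Fix a $\Gamma$-invariant lattice $\mathfrak g_\Z\subset\mathfrak g_\Q$. A rational parabolic subgroup $\bQ=q\mathbf Pq^{-1}$, with $q\in\mathbf G(\Q)$ and $P\in\mathcal P$, is said to have \emph{type} $P$. Its \emph{flag} at $g\in G$ is $gqP\in G/P$. If $\bQ$ is maximal, let $v_{\bQ}$ generate the top exterior power of the intersection of $\mathfrak g_\Z$ with its nilradical.

For a minimal rational parabolic subgroup $\bB$, let $\bB^{i}\supseteq\bB$ be the one of type $P_i$. Define $H_{\bB}(g)\in\fa_0$ by
\[\omega_i(H_{\bB}(g))=-\log\|gv_{\bB^i}\|\qquad(1\le i\le r).\]
The functions $t\mapsto H_{\bB}(a_tg)$ are uniformly Lipschitz. We call $\bB$ \emph{$c$-reduced} for $g$ if $\psi_i(H_{\bB}(g))\ge-c$ for all $i$.

We use three facts from reduction theory \cite[\S\S13, 15]{Bo}. There are finitely many $\Gamma$-classes of minimal rational parabolic subgroups. Arithmetic subgroups of $M_{P_0}N_{P_0}$ are cocompact. There is $c_0$ such that every $g$ has a $c_0$-reduced $\bB$.

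\begin{lemma}\label{lem:reduced}
If $\bB$ and $\bB'$ are both $c$-reduced for $g$, then $H_{\bB'}(g)=H_{\bB}(g)+O_c(1)$. If also $\psi_i(H_{\bB}(g))$ exceeds a constant depending on $c$, then $\bB'^{\,i}=\bB^i$.
\end{lemma}

\begin{proof}
Put $H=H_{\bB}(g)$. After translating by $\Gamma$, we may assume that $\bB=q\mathbf P_0q^{-1}$ with $q$ in a fixed finite set, and that $gq=k\exp(-H)p$ with $k\in K$ and $p$ in a fixed compact subset of $P_0$.

Let $V$ be the $\mathbf G$-module generated by $v=v_{\mathbf P_i}$. The weights of $\fa_0$ on $V/\R v$ have the form $\omega_i-\sum n_j\psi_j$ with $n_j\ge0$ and $n_i\ge1$. Let $\bQ\ne\bB^i$ have type $P_i$. Then $q^{-1}v_{\bQ}$ projects to a non-zero vector of a fixed lattice in $V/\R v$, and $p$ acts on this quotient with bounded inverse. Therefore
\[-\log\|gv_{\bQ}\|\le\omega_i(H)-\psi_i(H)+O_c(1).\]
It follows that $\omega_i(H_{\bB'}(g))\le\omega_i(H)+O_c(1)$ for all $i$, and symmetry gives the first claim. The displayed inequality then gives the second.
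\end{proof}

\subsection{The compactification}
We use the following properties of $\overline X$ \cite[\S III.14]{BJ}.

\begin{enumerate}
\item[(C1)] $\overline X$ is compact and metrizable, and $G$ acts on it continuously. The closure of $e(P)$ is $\bigcup_{Q\subseteq P}e(Q)$. The set $e(P)$ is a finite union of locally closed orbits $Gz_{P,q}$, with $q$ in a finite subset of $\mathbf G(\Q)$ containing $1$. The stabilizer of $z_{P,q}$ is $A_PN_P(P\cap q^{-1}\Gamma q)$, and its identity component is $A_PN_P$. We put $\xi(gz_{P,q})=gP$.
\item[(C2)] A sequence in $X$ converges to $gz_{P,q}$ if and only if it can be written as $g_n\exp(-Y_n)u_nq^{-1}\Gamma$, where $g_n\to g$, $u_n\in N_P$, $Y_n\in\fa_P$, and $\psi_i(Y_n)\to\infty$ for all $i\in I(P)$.
\end{enumerate}

\section{Coding trajectories by templates}\label{sec:coding}
In this section we prove that $m_\nu\in\cR$.

\subsection{Closing templates}
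\begin{lemma}\label{lem:close}
A template with endpoints $H$ and $H'$ can be extended to a loop by adding time $O(\|H\|+\|H'\|)$.
\end{lemma}

\begin{proof}
Any $\beta$ can be brought to $\alpha$ by reflections in positive roots which are negative on the current vector. These are moves at every point of $\fC$. We have $\omega_i(\alpha)>0$: every term in the sum is non-negative, and they cannot all vanish, since $N_{P_i}$ and its opposite generate $G$.

Starting from $H'$, travel with velocity $-\pi_P\alpha$, where $\fa_P^+$ is the current face. Each $\omega_i$ with $i\in I(P)$ decreases at the rate $\omega_i(\alpha)$. So the path passes to smaller and smaller faces, and reaches $0$ in time $O(\|H'\|)$. At the other end, argue backwards in time with the antidominant element of $W\alpha$.
\end{proof}

\subsection{Construction}
Let $\pr:\fa_0\to\fC$ be the nearest point projection. We use it as in the truncation of Langlands and Arthur \cite{Ar}. It is $1$-Lipschitz and piecewise linear. If $\pr Y\in\fa_P^+$, then $\pr Y-Y$ is a non-negative combination of the vectors dual to $\psi_j$, $j\notin I(P)$. Distinct simple roots have non-positive inner product, so in this case
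\begin{equation}\label{eq:pr}
\pr Y=\pi_PY\qquad\text{and}\qquad\psi_i(Y)\ge\psi_i(\pr Y)>0\quad\text{for }i\in I(P).
\end{equation}

Let $g\in G$. The constants in this subsection do not depend on $g$. For each integer $j\ge0$, choose $\bB_j$ which is $c_0$-reduced for $a_{j\Lambda}g$. By Lemma~\ref{lem:flag}(1) there is $t_j\in[j\Lambda,(j+1)\Lambda)$ such that the flag of $\bB_j$ at $a_{t_j}g$ has an orientation $[\beta_j]$. Put $H_j=H_{\bB_j}(a_{t_j}g)$.

Both $\bB_j$ and $\bB_{j+1}$ are $O(1)$-reduced throughout $[t_j,t_{j+1}]$. By Lemma~\ref{lem:reduced}, $H_{j+1}=H_j+O(1)$, and there is a constant $c_1$ such that $\bB_{j+1}^i=\bB_j^i$ whenever $\psi_i(H_j)\ge c_1$. We call such an index $j$ \emph{$i$-high}.

Define a continuous path $\widetilde H$, linear on each $[t_j,t_{j+1}]$, by $\widetilde H(t_0)=H_0$ and
\[\omega_i(\widetilde H(t_{j+1}))=
\begin{cases}\omega_i(\widetilde H(t_j))-(t_{j+1}-t_j)\,\omega_i(\beta_j)&\text{if $j$ is $i$-high},\\
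\omega_i(H_{j+1})&\text{otherwise}.\end{cases}\]
For $\Theta>0$, let $Y_\Theta\in\fa_0$ satisfy $\psi_i(Y_\Theta)=\Theta$ for all $i$. Put
\[H(t)=\pr(\widetilde H(t)-Y_\Theta).\]

\begin{lemma}\label{lem:template}
We have $\widetilde H(t)=H_j+O(1)$ on $[t_j,t_{j+1}]$. If $\Theta$ is larger than a constant, then $H$, with $\beta_j$ attached to $[t_j,t_{j+1}]$, is a template on every compact interval.
\end{lemma}

\begin{proof}
Fix $i$, and consider a maximal run of consecutive $i$-high indices. At its first index, $\omega_i(\widetilde H(t_j))=\omega_i(H_j)$. Throughout the run, and at the following index, $\bB_j^i$ is a single group $\bQ$.

Let $\hat f(t)$ be minus the logarithm of the length of the longest $\alpha$-eigencomponent of $a_tgv_{\bQ}$. This function is piecewise linear with $O(1)$ break points, and $\hat f(t_j)=\omega_i(H_j)+O(1)$. By Lemma~\ref{lem:flag}(2), $\hat f'(t_j)=-\omega_i(\beta_j)$. So $\hat f$ and $\omega_i(\widetilde H)$ have equal increments on all but $O(1)$ intervals of the run. On each remaining interval their increments differ by $O(1)$. This proves the first claim.

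Now let $t\in[t_j,t_{j+1}]$ and $H(t)\in\fa_P^+$. By \eqref{eq:pr}, $\psi_i(\widetilde H(t))>\Theta$ for all $i\in I(P)$. If $\Theta$ is large, $j$ is therefore $i$-high for all these $i$. So on a piece in $\fa_P^+$ we have
\[\omega_i(H')=\omega_i(\widetilde H')=-\omega_i(\beta_j)\qquad(i\in I(P)),\]
that is, $H'=-\pi_P\beta_j$. Taking $t=t_{j+1}$, we also see that $\bB_j$ and $\bB_{j+1}$ lie in one subgroup of type $P$. Applying Lemma~\ref{lem:flag}(3) to its flag shows that $\beta_{j+1}$ is obtained from $\beta_j$ by moves at $H(t_{j+1})$.
\end{proof}

\subsection{The relation to the cusp regions}
\begin{lemma}\label{lem:label}
Let $\mathcal Y\subset e(\sigma)$ be compact. For every large enough $\Theta$, there is an open neighborhood $O$ of $\mathcal Y$ in $\overline X$ such that, for all $g$, the template has label $\sigma$ whenever $a_tg\Gamma\in O$.
\end{lemma}

\begin{proof}
Write $\sigma=(P,[\beta])$. Consider a sequence of pairs $(g,t)$ with $a_tg\Gamma\to z\in\mathcal Y$, and let $t\in[t_j,t_{j+1}]$. It suffices to show that the label is eventually $\sigma$.

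Apply (C2), with $\lim g_n$ in a compact set depending only on $\mathcal Y$. We obtain minimal subgroups $\bB'$ with $H_{\bB'}(a_tg)=Y_n+O_{\mathcal Y}(1)$, such that the flags at $a_tg$ of the subgroups of type $P$ containing them tend to $\xi(z)$. By Lemma~\ref{lem:reduced}, eventually $\bB_j$ lies in the same subgroup of type $P$, and $\widetilde H(t)=Y_n+O_{\mathcal Y}(1)$. Since $\xi(z)$ is fixed by the flow and $|t-t_j|\le2\Lambda$, eventually $\beta_j\in W_P\beta$.

If $\Theta$ is large in terms of $\mathcal Y$, then $\psi_i(\widetilde H(t))<\Theta$ for $i\notin I(P)$. So $\psi_i(H(t))=0$ for these $i$, by \eqref{eq:pr}. As $\pr$ is Lipschitz, $H(t)-Y_n$ is bounded. Hence $\psi_i(H(t))>0$ eventually for $i\in I(P)$.
\end{proof}

\begin{proposition}\label{prop:necessary}
In the setting of Theorem~\ref{thm:main}(1), $m_\nu\in\cR$.
\end{proposition}

\begin{proof}
Averaging over $\{a_t:0\le t\le1\}$ does not change $m_\nu$, so we may assume that the $\mu_n$ are invariant under the flow. Let $\cR^-$ be the closed convex set of vectors which are dominated coordinatewise by an element of $\cR$. Choose compact sets $\mathcal Y_\sigma\subset e(\sigma)$, and then $\Theta$ and $O_\sigma$ as in Lemma~\ref{lem:label}.

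For $\mu_n$-almost every $x$, the frequencies of visits to the sets $O_\sigma$ exist, and the trajectory returns to some compact set at arbitrarily large times. At these times $H(t)$ is bounded. Lemmas~\ref{lem:close} and~\ref{lem:label} show that the vector of frequencies lies in $\cR^-$. Integrating gives $(\mu_n(O_\sigma))_\sigma\in\cR^-$, and letting $n\to\infty$ gives $(\nu(\mathcal Y_\sigma))_\sigma\in\cR^-$.

Exhausting the sets $e(\sigma)$, we obtain $m_\nu\in\cR^-$. Since $m_\nu$ is a probability vector, it lies in $\cR$.
\end{proof}

\section{The covering lemma and the entropy bound}\label{sec:cover}
Put $d_T(g,g')=\max_{0\le t\le T}d(a_tg,a_tg')$, and fix a small $\eta>0$. In exponential coordinates, one sees that a $d_T$-ball of small radius $\eta'$ has measure $\asymp_{\eta'}e^{-Th_G}$. The same computation applies in any closed connected subgroup $S$ normalized by the flow, using right Haar measure. Taking maximal separated sets gives two consequences, uniformly in $T$.

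\begin{enumerate}
\item[(B1)] A set of $d_T$-diameter at most $2\eta$ is covered by $O_{\eta'}(1)$ $d_T$-balls of radius $\eta'$.
\item[(B2)] A fixed compact subset of $S$ is covered by $O(e^{Th_S})$ $d_T$-balls of radius $\eta$, where $h_S$ is the sum of the positive exponents of $a$ on $S$.
\end{enumerate}

The following is a form of Katok's covering argument \cite{Kat}; compare \cite[Lemma 7.3]{M1}.

\begin{lemma}[covering lemma]\label{lem:cover}
Let $T\in\mathbb N$, and let $\mathcal E$ be a finite Borel partition of $X$. Suppose that for every $x\in E\in\mathcal E$, the set $\{g\in B_{2\eta}:gx\in E\}$ is covered by $N(E)$ $d_T$-balls of radius $\eta$. Then every $a$-invariant probability measure $\mu$ satisfies
\[Th_\mu(a)\le h_\mu(a^T,\mathcal E)+\sum_{E\in\mathcal E}\mu(E)\log N(E)+C,\]
where $C$ does not depend on $T$, $\mathcal E$ or $\mu$.
\end{lemma}

\begin{proof}
By ergodic decomposition, it suffices to bound $h_\mu(a^T)$ when $\mu$ is invariant and ergodic under $a^T$. Choose $x_0$ with $\mu(B_\eta x_0)>0$. For a word $E_0,\dots,E_{n-1}$, consider
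\[S=\{g\in B_\eta:a^{jT}gx_0\in E_j\text{ for }0\le j<n\}.\]
Suppose that a $d_{jT}$-ball of radius $\eta$ contains $g_0\in S$. Apply the hypothesis at $a^{jT}g_0x_0$ to the elements $a^{jT}gg_0^{-1}a^{-jT}$. It splits the part of $S$ in this ball into $N(E_j)$ sets of $d_{(j+1)T}$-diameter at most $2\eta$. By (B1) and induction, $S$ is covered by $\prod_je^CN(E_j)$ $d_{nT}$-balls of radius $\eta$.

Let $s$ be the right side of the asserted inequality. By the ergodic and Shannon--McMillan--Breiman theorems, a subset of $B_\eta x_0$ of measure bounded below is covered by the images of $e^{n(s+o(1))}$ such balls. By (B1), the same holds with any fixed radius $\eta'>0$.

Let $\mathcal Q$ be a finite partition with $\mu$-null boundary, and let $\epsilon>0$. Choose $\eta'$ so that the set $\{x:B_{2\eta'}x\not\subset\mathcal Q(x)\}$ has measure less than $\epsilon$. Discard the points which visit this set more than $2\epsilon n$ times in $n$ steps. The image of a ball which contains a remaining point meets at most $|\mathcal Q|^{2\epsilon n}$ atoms of $\bigvee_{j<n}a^{-jT}\mathcal Q$. The Shannon--McMillan--Breiman theorem now gives $h_\mu(a^T,\mathcal Q)\le s+2\epsilon\log|\mathcal Q|$. Let $\epsilon\to0$ and take the supremum over $\mathcal Q$.
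\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
By Proposition~\ref{prop:necessary}, only the two inequalities remain. Let $\mathcal E_j$ be finite partitions of $\overline X$ with $\nu$-null boundaries and with diameters tending to $0$. For $E\in\mathcal E_j$, let $N_T(E)$ be the least number of open $d_T$-balls of radius $\eta$ which cover
\[\{g\in\overline{B_{2\eta}}:g\overline E\cap\overline E\ne\emptyset\}.\]
By (B2), $N_T(E)\ll e^{Th_G}$. The entropy of a partition with $\nu$-null boundary is upper semicontinuous at $\nu$. So Lemma~\ref{lem:cover} gives
\begin{equation}\label{eq:tail}
\limsup_{n\to\infty}h_{\mu_n}(a)\le h_\nu(a)+\frac1T\int\log N_T(\mathcal E_j(z))\,d\nu(z)+\frac CT.
\end{equation}

Let $z\in e(P,[\beta])$, and write $\xi(z)=kP$ with $\Ad(k^{-1})\alpha=\beta$. The action on $\overline X$ is continuous. So, as $j\to\infty$, the set defining $N_T(\mathcal E_j(z))$ is eventually contained in any given neighborhood of $\operatorname{Stab}(z)\cap\overline{B_{2\eta}}$. By (C1), this compact set lies in finitely many right cosets of $kA_PN_Pk^{-1}$. Thus (B2) gives
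\[\limsup_{j\to\infty}N_T(\mathcal E_j(z))\ll_z e^{Th(N_P,\beta)}.\]
Let $j\to\infty$ and then $T\to\infty$ in \eqref{eq:tail}, using Fatou's lemma both times. This proves the first inequality.

An ergodic measure on $e(P,[\beta])$ is carried by one fiber of $\xi$ in one $G$-orbit. This fiber is a quotient of $M_P$ by a discrete subgroup, and $a$ acts on it as the $M_P$-component of $\exp\beta$. The proof of Lemma~\ref{lem:cover} applies to this quotient. With the trivial partition and $T\to\infty$, it shows that
\begin{equation}\label{eq:levi}
\text{every invariant probability measure on $e(P,[\beta])$ has entropy at most }h(L_P,\beta).
\end{equation}
As $h(P,\beta)=h(L_P,\beta)+h(N_P,\beta)$, the second inequality follows.
\end{proof}

\section{Constructing measures from templates}\label{sec:construct}
We enlarge a given loop by a factor $R\to\infty$, and bound from below the measure of the set of points in a $U$-orbit which follow it. Some care is needed to keep the resulting measures tight in each $e(P)$, uniformly over all loops.

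\subsection{Steps}\label{subsec:steps}
Fix a large compact ball $\Omega\subset U$, and write $|\cdot|$ for outer Haar measure on $U$. Let $\mathcal X,\mathcal X'\subset X$. A \emph{step} from $\mathcal X$ to $\mathcal X'$, of duration $T\ge1$, accuracy $\delta$ and weight $p$, assigns to every $x\in\mathcal X$ a set of elements $u\in\Omega$, of measure at least $p$, for which $a_Tux\in B_\delta\mathcal X'$. Three observations allow us to perform steps in succession.

First, a step may be started from $bx$, where $b\in B_{\eta'}$ and $\eta'$ is small. Write $u'b=yu$ with $u'\in U$ and $y\in ZU^-$. Then $u'$ lies in a fixed compact set $\Omega'$, the map $u\mapsto u'$ changes measure by a factor of at most $2$, and
\begin{equation}\label{eq:shadow}
a_tu'bx\in B_{C\eta'}\,a_tux\qquad\text{for all }t\ge0.
\end{equation}

Second, let $S\subset U$ be the set of perturbations used up to time $T$. After one more step, of weight $p$, it is replaced by a set $S'$ of products $a_{-T}u'a_Tu$ with $u\in S$. Integrate the indicator of a Borel set containing $S'$, evaluated at this product, over $(u,u')\in U\times\Omega'$. This gives
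\begin{equation}\label{eq:weights}
|S'|\ge p\,|S|/(2|\Omega'|).
\end{equation}

Third, conjugation by $a_{-t}$ contracts $U$, so all these products lie in a fixed compact set. For the same reason, later steps displace the trajectory within a given step by a bounded element. This element tends to the identity as the time remaining in the step tends to infinity.

\subsection{Following one piece}
For $Q\in\mathcal P$, let $C_Q$ be the identity component of the center of $L_Q$. It is the product of $A_Q$ and a group in which $\Gamma$ is cocompact. The derived group of $\mathbf L_Q$ is a product of simply connected almost $\Q$-simple factors. Call a factor \emph{active} for $\beta$ if $\beta$ has a non-zero component in it. Let $D_{Q,\beta}$ be the group of real points of the product of the active factors. Thus $\beta=\beta_C+\beta_D$, with $\beta_C\in\operatorname{Lie}C_Q$ and $\beta_D\in\operatorname{Lie}D_{Q,\beta}$.

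Write $D=D_{Q,\beta}$ and $\Gamma_D=\Gamma\cap D$. By strong approximation and Moore's theorem, $\exp(t\beta_D)$ is mixing on $D/\Gamma_D$. This has the following standard consequence \cite[Proposition 2.2.1]{KM}.
\begin{enumerate}
\item[(E)] Let $v$ be uniformly distributed in the unit ball of the expanding subgroup of $\exp\beta_D$ in $D$. Then $\exp(t\beta_D)vy$ equidistributes in $D/\Gamma_D$ as $t\to\infty$, uniformly for $y$ in compact sets.
\end{enumerate}
In particular, the distributions of $\exp(t\beta_D)v\Gamma_D$, $t\ge0$, form a tight family. We may therefore fix a proper function $\varphi\ge0$ on $D/\Gamma_D$ whose integral against each of them is at most $1$.

Let $H\in\fa_Q^+$, and let $k\in N_K(\fa)$ satisfy $\Ad(k^{-1})\alpha=\beta$. A \emph{pure} set and a \emph{mixed} set of type $(H,\beta)$ have the respective forms
\[k\,\mathcal C\exp(-RH)\Gamma\ \ (\mathcal C\subset C_Q),\qquad
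k\,N_Q\,\mathcal C\exp(-RH)\Gamma\ \ (\mathcal C\subset C_QD_{Q,\beta}),\]
where $\mathcal C$ is compact. Neither $k$ nor $\mathcal C$ may depend on $R$.

\begin{lemma}\label{lem:steps}
Let $\delta>0$. For all large $R$, there are steps of accuracy $\delta$ as follows.
\begin{enumerate}
\item From any mixed set to a pure set of the same type. The duration and weight do not depend on $R$.
\item From any pure set of type $(H,\beta)$ to a mixed set of type $(H,\beta')$, if $\beta\mapsto\beta'$ is a move at $H$. The duration and weight do not depend on $R$.
\item From any pure set of type $(H(0),\beta)$ to a mixed set of type $(H(\ell),\beta)$, if $H(s)=H(0)-s\pi_P\beta$ lies in $\fa_P^+$ for $0<s<\ell$. The duration is $T=R\ell$, and the weight is $\gg_\delta e^{-T(h_G-h(P,\beta))}$.
\end{enumerate}
In (3), for $0\le t\le T$ we have
\begin{equation}\label{eq:shape}
a_tux\in B_\delta\,k\,d_tc_t\exp\big(-RH(t/R)+Y\big)N_P\Gamma.
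\end{equation}
Here $Y\in\fa_P$ is bounded independently of $R$, the element $c_t$ lies in a compact subset of $C_P$ depending only on $P$, and $d_t\in D_{P,\beta}$ satisfies $\int_0^T\varphi(d_t\Gamma_D)\,dt\le4T$.
\end{lemma}

\begin{proof}
For a step of fixed duration it suffices to find one $u$ in the interior of $\Omega$, away from its boundary, with accuracy $2\delta/3$. A neighborhood of fixed size then works as well. Note that $a_tk=k\exp(t\beta)$.

(1) Let $x=kndc\exp(-RH)\Gamma$, with $n\in N_Q$, and with $d\in D_{Q,\beta}$ and $c\in C_Q$ in fixed compact sets. By (E), for any large fixed $\tau$ there is $v$ with $\exp(\tau\beta_D)vd\in B_{\delta/3}\Gamma_D$. Take $u=kvk^{-1}$. Since $\Gamma_D$ commutes with $C_Q$,
\[a_\tau ux\in B_{\delta/3}\,k\,c\exp(\tau\beta_C)\exp(-RH)N_Q\Gamma.\]
Modulo $\Gamma$, the element of $N_Q$ lies in a fixed compact set. Conjugation by $\exp(-RH)$ shrinks this set to the identity as $R\to\infty$. So we reach the pure set defined by the elements $c\exp(\tau\beta_C)$.

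(2) Let $\beta'=s_\gamma\beta$ with $\gamma>0$. Choose $V\in\mathfrak g_\gamma$ so that $s=\exp(V)\exp(\vartheta V)\exp(V)$ lies in $N_K(\fa)$ and represents $s_\gamma$. Let $x=kc\exp(-RH)\Gamma$. If $\gamma(\beta)=0$, take $u=1$ and duration $1$.

If $\gamma(\beta)\neq0$ and $\gamma(H)=0$, then $s$ lies in a factor which is active for $\beta'$. So $x=(ks)s^{-1}c\exp(-RH)\Gamma$ already lies in a mixed set of type $(H,\beta')$. Again take $u=1$ and duration $1$.

Otherwise $\gamma(H)>0$ and $\gamma(\beta)<0$. Then $u=k\exp(\vartheta V)k^{-1}$ lies in $U$, $u^-=k\exp(-V)k^{-1}$ lies in $U^-$, and $\exp(-V)\in N_Q$. We have $ux=u^-\,ks\exp(-V)\,c\exp(-RH)\Gamma$. Choose $\tau$ so that $a_\tau u^-a_{-\tau}\in B_{\delta/2}$. Then
\[a_\tau ux\in B_{\delta/2}\,ks\,N_Q\exp(\tau\beta')\,c\exp(-RH)\Gamma,\]
as required.

(3) Put $b_t=\exp(t\beta)$. Its expanding subgroup is the product of its intersections with $N_P^-$, $N_P$ and $D=D_{P,\beta}$, where $N_P^-$ is opposite to $N_P$. Haar measure is the product measure in these coordinates. Take $u=kv_1v_2v_3k^{-1}$ accordingly, with:
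\begin{itemize}
\item $b_Tv_1b_{-T}$ in a ball of radius $\delta$;
\item $v_2$ in the unit ball;
\item $v_3$ in the unit ball, such that the value of $\varphi(\exp(t\beta_D)v_3\Gamma_D)$ at $t=T$ and its average over $[0,T]$ are both at most $4$.
\end{itemize}
By Markov's inequality, at least half of all $v_3$ qualify. So the weight is $\gg_\delta e^{-Th(N_P^-,\beta)}$, and $h(N_P^-,\beta)=h_G-h(P,\beta)$.

Let $x=kc\exp(-RH(0))\Gamma$. The element $c$ lies in $C_P$, because $H(0)$ is in the closure of $\fa_P^+$. Let $d_t$ represent $\exp(t\beta_D)v_3\Gamma_D$. Write $c\exp(t\beta_C)$ as the product of $\exp(t\pi_P\beta+Y)$ and an element of $C_P\cap M_P$, and reduce the latter modulo $\Gamma$. This gives \eqref{eq:shape}. We may take $d_T$ in a fixed compact set.

Let $H(\ell)\in\fa_Q^+$, so that $Q\supseteq P$. Consider a factor of the derived group of $\mathbf L_Q$ which is not contained in $\mathbf L_P$. It has a simple root $\psi_i$ with $i\in I(P)\smallsetminus I(Q)$. This root is positive on the piece and vanishes at its end, so $\psi_i(\pi_P\beta)\ne0$. That number depends only on the component of $\beta$ in the factor. Hence the factor is active, and it follows that
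\[D_{P,\beta}\subset D_{Q,\beta},\qquad C_P\subset C_QD_{Q,\beta},\qquad N_P\cap L_Q\subset D_{Q,\beta}.\]
Finally, $N_P=N_Q(N_P\cap L_Q)$. The second factor commutes with $\exp(-RH(\ell))$ and is compact modulo $\Gamma$. So at $t=T$, \eqref{eq:shape} places the point in $B_\delta$ times a mixed set of type $(H(\ell),\beta)$.
\end{proof}

\subsection{Following a loop}
\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Suppose first that $m$ is the distribution of a loop of length $\ell$. Start at $x_0=k\Gamma$, where $k\in N_K(\fa)$ and $\Ad(k^{-1})\alpha$ is the first $\beta$ of the loop. Follow each piece by a step of kind (3) and each move by a step of kind (2). After each of these, perform a step of kind (1).

The number of steps depends only on the loop. By \eqref{eq:shadow}, we may fix $\delta$ so small that the accumulated error stays below $\epsilon_0/3$ and within the range where \eqref{eq:shadow} applies. At the end $H=0$, so we have arrived in a compact set independent of $R$. By (E) for $G$, one more step, of bounded duration and with weight bounded below, leads from this compact set to $B_\delta x_0$. This resets the error. We choose its duration so that the total duration $T=R\ell+O(1)$ is an integer.

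Repeat the whole procedure $n$ times. By \eqref{eq:weights}, we obtain a bounded set $S_n\subset U$ with
\[|S_n|\ge\big(c\,e^{-R\ell(h_G-h(m))}\big)^n,\]
where $c>0$ does not depend on $R$ or $n$. The trajectories $\{a_tux_0:0\le t\le nT\}$, $u\in S_n$, stay in a compact set $X_R$ independent of $n$.

Let $\eta'$ be much smaller than the injectivity radius on $X_R$. Pass to a part of $S_n$ of diameter less than $\eta'$ and of measure $\gg_R|S_n|$. In it choose a maximal set $E_n$ such that $a_{nT}u'u^{-1}a_{-nT}\notin B_{\eta'}$ for distinct $u,u'\in E_n$. Then $\#E_n\gg_R|S_n|e^{nTh_G}$. At the first integer time at which $a_tu'u^{-1}a_{-t}$ leaves $B_{\eta'}$, the two trajectories are at least $\eta'$ apart in $X$. So $E_nx_0$ is $(nT,\eta')$-separated.

We apply Misiurewicz's construction \cite[proof of Theorem 8.6]{Wa} on $\overline X$, and then average over $\{a_t:0\le t\le1\}$. This gives an invariant measure $\mu_R$ on $X_R$, which is a limit of the time averages of these trajectories, with
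\[h_{\mu_R}(a)\ge h_G-\frac{R\ell(h_G-h(m))+O(1)}{R\ell+O(1)}\xrightarrow[R\to\infty]{}h(m).\]

Let $\nu$ be a limit point of $\mu_R$ as $R\to\infty$. For $\sigma=(P,[\beta])$ and $\epsilon>0$, let $\mathcal Y_{\sigma,\epsilon}\subset e(P)$ consist of the points $bkdc\,z_{P,1}$, where:
\begin{itemize}
\item $b\in\overline{B_{\epsilon_0}}$ and $k\in N_K(\fa)$, with $\beta'=\Ad(k^{-1})\alpha\in[\beta]$;
\item $d$ lies in a compact lift to $D_{P,\beta'}$ of $\{\varphi\le4/\epsilon\}$;
\item $c$ lies in the compact set of \eqref{eq:shape}.
\end{itemize}
This compact set does not depend on the loop.

During a piece with label $\sigma$, we have $\varphi(d_t\Gamma_D)\le4/\epsilon$ for a proportion at least $1-\epsilon$ of the time. Discard an arbitrarily small fixed proportion at both ends of the piece. At the remaining times, \eqref{eq:shape}, (C2) and the third observation of \S\ref{subsec:steps} show that the trajectory approaches $\mathcal Y_{\sigma,\epsilon}$ uniformly as $R\to\infty$. Therefore
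\begin{equation}\label{eq:tight}
\nu(\mathcal Y_{\sigma,\epsilon})\ge(1-\epsilon)\,m(\sigma)\qquad\text{for all }\sigma,\epsilon.
\end{equation}

For general $m\in\cR$, take loops whose distributions tend to $m$, and pass to a limit of the corresponding measures $\nu$. Inequality \eqref{eq:tight} survives, because the sets $\mathcal Y_{\sigma,\epsilon}$ are compact and fixed. A diagonal argument gives invariant measures $\mu_n\to\nu$ for which \eqref{eq:tight} holds and $\liminf h_{\mu_n}(a)\ge h(m)$.

Since $\xi(\mathcal Y_{\sigma,\epsilon})\subset\overline{B_{\epsilon_0}}F(\sigma)$, the set $\mathcal Y_{\sigma,\epsilon}$ meets no $e(\sigma')$ with $\sigma'\neq\sigma$. Thus $m_\nu\ge m$, and so $m_\nu=m$. Part (1) now gives $h_{\mu_n}(a)\to h(m)$.
\end{proof}

\section{Deducing the results}

\subsection{Proofs of Theorem~\ref{thm:finite} and Corollary~\ref{cor:escape}}
\begin{proof}[Proof of Theorem~\ref{thm:finite}]
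By (C1), the set $O_P=\bigcup_{Q\supseteq P}e(Q)$ is open. Exhaust each $e(\sigma)$ by an increasing sequence of compact sets $\mathcal Y_{\sigma}^j$. Let $\chi^j$ be a partition of unity subordinate to the open cover
\[O_P\smallsetminus\bigcup_{\sigma'\ne\sigma}\mathcal Y^j_{\sigma'},\qquad\sigma=(P,[\beta])\in\Sigma.\]
It has the required supports, and $m^j(\nu):=(\int\chi_\sigma^j\,d\nu)_\sigma$ tends to $m_\nu$ for every invariant $\nu$.

Let $\mathcal M$ be the closure, among measures on $\overline X$, of the set of invariant probability measures on $X$. For $\nu\in\mathcal M$, let $\bar h(\nu)$ be the supremum of $\limsup h_{\mu_n}(a)$ over all $\mu_n\to\nu$. The functions
\[g_j(\nu)=\operatorname{dist}(m^j(\nu),\cR)+\big(\bar h(\nu)-h(m^j(\nu))\big)^+\]
are upper semicontinuous and uniformly bounded on the compact space $\mathcal M$. By Theorem~\ref{thm:main}(1), they tend to $0$ pointwise. So their integrals against any probability measure on $\mathcal M$ tend to $0$.

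By the minimax theorem \cite{Fan}, some finite convex combination of the $g_j$ is less than $\epsilon$ on all of $\mathcal M$. The expression defining $g_j$ is convex in $\chi^j$. So the same convex combination of the $\chi^j$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:escape}]
Pass to a subsequence which realizes the upper limit and converges on $\overline X$ to some $\nu$. Then $\nu|_X=\mu$. Deleting from a loop its pieces with label $\sigma_G$ leaves a loop. Hence, if $\mu(X)<1$, the normalized restriction of $m_\nu$ to $\Sigma\smallsetminus\{\sigma_G\}$ lies in $\cR$. The inequality now follows from Theorem~\ref{thm:main}(1), \eqref{eq:levi} and \eqref{eq:var}. For equality, take $\mu+(1-\mu(X))\mu_n'$, where $\mu_n'$ is a sequence realizing $h_\infty(a)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:P}}
Let $\rho$ and $\rho_{L_P}$ be the half sums of the positive roots of $G$ and $L_P$ in $\Phi$. Applying $x^+=\frac12(|x|+x)$ to the roots in $N_P$ gives
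\begin{equation}\label{eq:half}
h(P,\beta)=\tfrac12h_G+\tfrac12h(L_P,\beta)+\rho(\pi_P\beta),\qquad\tfrac12h(L_P,\beta)=\max_{w\in W_P}\rho_{L_P}(w\beta).
\end{equation}
Identify $\fa_0^*$ with $\fa_0$, and regard its elements as functionals on $\fa$. For $\lambda\in\fa_0$, put
\[\cN(\lambda)=\max_{\beta\in W\alpha}\big(\tfrac12h(L_{P_0},\beta)+\lambda(\beta)\big).\]
This function is convex. It is also $W_0$-invariant, because each element of $W_0$ is induced by an element of $W$ which preserves $\fa_0$ \cite[\S5]{BT1}.

The difference $\rho^P=\rho_{L_P}-\rho_{L_{P_0}}$ lies in $\fa_0$. It is the half sum of the positive $\Q$-roots of $L_P$. By \eqref{eq:half}, for $\lambda\in\fa_P$ we have
\begin{equation}\label{eq:N}
\cN(\rho^P+\lambda)=\max_{\beta\in W\alpha}(\rho_{L_P}+\lambda)(\beta)=\max_{\beta\in W\alpha}\big(\tfrac12h(L_P,\beta)+\lambda(\beta)\big).
\end{equation}
Hence $b_P(a)=\frac12h_G+\min_{\lambda\in\fa_P}\cN(\rho^P+\lambda)$. For $P=P_0$ the minimum is at $\lambda=0$, by convexity and invariance. This gives the value stated in the theorem.

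The bound $h_{\infty,P}(a)\le b_P(a)$ follows from \eqref{eq:balance} and \eqref{eq:var}. For the converse, let $\lambda\in\fa_P$ be a minimizer, and let $\mathcal F\subset W\alpha$ be the set where $\zeta=\rho_{L_P}+\lambda$ is maximal. We need three properties of $\mathcal F$.
\begin{enumerate}
\item[(a)] For $\beta\in\mathcal F$, we have $\frac12h(L_P,\beta)+\lambda(\beta)=b_P(a)-\frac12h_G$. This follows from \eqref{eq:half} and \eqref{eq:N}.
\item[(b)] $0\in\pi_P(\conv\mathcal F)$. Otherwise a small change in $\lambda$ would lower the maximum.
\item[(c)] For $Y\in\fa_P$, any $\beta\in\mathcal F$ can be brought by moves at $Y$ to a maximizer of $\langle Y,\cdot\rangle$ on $\mathcal F$.
\end{enumerate}
To see (c), note that $\mathcal F$ is an orbit of the reflection group which fixes $\zeta$. If $\beta$ is not a maximizer, then some root $\gamma$ of this group has $\gamma(Y)\gamma(\beta)<0$. Reflecting in $\gamma$ increases $\langle Y,\beta\rangle$.

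It suffices to construct templates in the face $\fa_P^+$, of length $n\to\infty$ and with endpoints $o(n)$, along which the average of $\frac12h(L_P,\beta)$ tends to $b_P(a)-\frac12h_G$. Indeed, Lemma~\ref{lem:close} then gives $m\in\cR$ supported on the labels $(P,\cdot)$, and $h(m)=b_P(a)$ by \eqref{eq:half} and \eqref{eq:balance}.

Let $P$ be maximal and $Y\in\fa_P^+$. Let $\beta^-$ minimize and $\beta^+$ maximize $\langle Y,\cdot\rangle$ on $\mathcal F$. By (b), $\langle Y,\beta^-\rangle\le0\le\langle Y,\beta^+\rangle$. If one of these numbers is $0$, use the corresponding constant template at $Y$. Otherwise go up the ray with $\beta^-$, turn to a maximizer using (c), and come back down; compare \cite[Remark 3.5]{M2}. In both cases (a) gives the required average.

Now suppose that $P$ has no other associate. We use Blackwell's approachability argument \cite{Bl}. Given $Y_j\in\fa_P$, let $\beta_j$ be a maximizer of $\langle Y_j,\cdot\rangle$ on $\mathcal F$, obtained from $\beta_{j-1}$ as in (c). Travel linearly for unit time to $Y_{j+1}=Y_j-\pi_P\beta_j$. By (b), $\langle Y_j,\beta_j\rangle\ge0$. So
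\[\|Y_{j+1}\|^2\le\|Y_j\|^2+\|\alpha\|^2,\]
and $Y_n=O(\sqrt n)$. By (a), the average of $\frac12h(L_P,\beta_j)$ tends to $b_P(a)-\frac12h_G$.

For generic $Y_0$, no $Y_j$ lies on a root hyperplane of $\fa_P$. The path $Y(t)$ then crosses these hyperplanes at isolated times. Between crossings, choose $w\in W$ preserving $\fa_0$ with $wY(t)\in\fC$, and replace $(Y,\beta)$ by $(wY,w\beta)$. The face containing $wY$ belongs to an associate of $P$, hence to $P$. So $w$ commutes with $\pi_P$ and preserves $h(L_P,\cdot)$.

The folded path is continuous. At a crossing, $w$ changes by an element which fixes the current point, and such an element is a product of reflections in roots vanishing there. Moves are $W$-equivariant. So the folded path is a template of the required kind. \qed

\subsection{Proof of Theorem~\ref{thm:cusp}}
Write $\rho^i=\rho^{P_i}$, let $\varpi_i$ be the fundamental weights of $\fa_0$, and put $n_i=\min_t\cN(\rho^i+t\varpi_i)$. Theorem~\ref{thm:P} gives $h_\infty(a)\ge\frac12h_G+\max_in_i$. By \eqref{eq:balance}, \eqref{eq:var}, \eqref{eq:half} and \eqref{eq:N}, it remains to find one $\lambda\in\fa_0$ with
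\begin{equation}\label{eq:goal}
\cN(\rho^Q+\pi_Q\lambda)\le\max_in_i\qquad\text{for all }Q\ne G.
\end{equation}
Write $u\prec v$ if $u\in\conv(W_0v)$. This implies $\cN(u)\le\cN(v)$. We use two observations.

First, let $\mathcal Z_P$ be the convex hull of the orbit of $\rho^P$ under the rational Weyl group of $L_P$. It is the sum of the segments $[-\frac12,\frac12]\psi$ over the positive $\Q$-roots $\psi$ of $L_P$. For $Q\subseteq P$, write $\mathcal Z_P=\mathcal Z_Q+\mathcal Z'$, where $\mathcal Z'$ is the sum over the remaining roots. The set $\mathcal Z'$ is invariant under the rational Weyl group of $L_Q$, and $\pi_Q$ is the average over this group. So $\pi_Q\mathcal Z_P\subset\mathcal Z'$, and
\begin{equation}\label{eq:zon}
\rho^Q+\pi_Q\kappa\in\mathcal Z_P\qquad\text{for all }\kappa\in\mathcal Z_P.
\end{equation}
In particular $\rho^Q\prec\rho^P$.

Second, let $w_0$ be the longest element of $W_0$. If $w_0\varpi_i=-\varpi_i$, then $\rho^i+t\varpi_i$ and $\rho^i-t\varpi_i$ are $W_0$-conjugate. In that case $n_i=\cN(\rho^i)$.

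If $-1\in W_0$, these observations prove \eqref{eq:goal} with $\lambda=0$, as well as the last assertion of the theorem. Otherwise the irreducible root system of $\fa_0$ is $A_r$ with $r\ge2$, $D_r$ with $r\geq5$ odd, or $E_6$. All roots then have the same multiplicity, and after rescaling $\cN$ we may take it to be $1$. We use Bourbaki's numbering, with roots of squared length $2$.

\emph{Type $D_r$, $r=2k+1\ge5$.} The second observation applies to $i\le r-2$. The dominant conjugate of $\rho^{r-1}$ and of $\rho^r$ is $(k,k,k-1,k-1,\dots,1,1,0)$, and that of $\rho^1$ is $(r-2,\dots,1,0,0)$. The first $r-2$ coordinates of the former are at most those of the latter, and the total sums satisfy $k(k+1)\le k(2k-1)$. Hence $\rho^{r-1},\rho^r\prec\rho^1$, and $\lambda=0$ works.

\emph{Types $A_r$ and $E_6$.} We first claim that
\begin{equation}\label{eq:inner}
\cN(\rho^k)\le\max_in_i\qquad\text{for }k\ne1,r.
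\end{equation}
In $E_6$, the second observation applies to $k=2,4$. The dominant conjugate of $\rho^3$ and of $\rho^5$ is $\frac12(\varpi_1+\varpi_2+\varpi_3+\varpi_5+\varpi_6)$, and that of $\rho^2$ exceeds it by $\frac12(\varpi_1+\varpi_6)$. These are half the weighted Dynkin diagrams of $A_4+A_1$ and $A_5$ \cite[\S8.4]{CM}. So $\rho^3,\rho^5\prec\rho^2$.

In $A_r$, put $n=r+1$. The sum of the coordinates of $\rho^k$ over a set $E$ of size $e$ is at most $\frac12(e(n-e)-\partial E)$. Here $\partial E$ is the number of edges of the complete bipartite graph $K_{k,n-k}$ which leave $E$. The Laplacian of this graph has spectral gap $\min(k,n-k)\ge2$, so $\partial E\ge2e(n-e)/n$. The sum is therefore at most $\frac{n-2}{2n}e(n-e)$.

For $\rho^1+t\varpi_1$, consider the largest sum of $e$ coordinates which includes the first coordinate, and the largest which excludes it. Their average with weights $e/n$ and $1-e/n$ is exactly $\frac{n-2}{2n}e(n-e)$. Thus $\rho^k\prec\rho^1+t\varpi_1$ for every $t$. This proves \eqref{eq:inner}.

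Next, we claim that the minimum $n_1$ is attained at some $t$ with $|t|\le t_0$, where $t_0=\frac{n-2}2$ in type $A_r$ and $t_0=2$ in type $E_6$. Suppose that $w(\rho^1+t_0\varpi_1)$ is dominant and that $w\varpi_1$ is a non-negative combination of simple roots. Then $\rho^1+t_0\varpi_1\prec\rho^1+t\varpi_1$ for $t\ge t_0$. The corresponding statement for $t\le-t_0$ follows, because $-\rho^1$ is conjugate to $\rho^1$ by an element fixing $\varpi_1$. In type $A_r$ take $w=1$. In type $E_6$ take $w=s_4s_3s_1$, for which
\[w(\rho^1+2\varpi_1)=\varpi_1+\varpi_3+\varpi_4+\varpi_6,\qquad 3w\varpi_1=\psi_1+3\psi_2+2\psi_3+3\psi_4+4\psi_5+2\psi_6.\]

For such a minimizing $t$, put
\[\lambda=t\|\varpi_1\|^2(\psi_1-\psi_r).\]
Then $\pi_{P_1}\lambda=t\varpi_1$ and $w_0\lambda=\lambda$. We check that $\kappa=\lambda-t\varpi_1$ lies in $\mathcal Z_{P_1}$. This set is convex and symmetric, so we may take $t=t_0$.

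In $E_6$, in the standard coordinates of $D_5$, we have $\kappa=\frac43(-3,1,-1,-1,-1)$ and $\rho^1=(4,3,2,1,0)$. Comparing partial sums of absolute values gives the claim. In $A_2$, $\kappa=-\rho^1$. In $A_r$ with $n\ge4$,
\[\kappa=\tfrac{n-2}{2n}(0;\,2-n,1,\dots,1,2-n,n),\qquad\rho^1=(0;\tfrac{n-2}2,\tfrac{n-4}2,\dots,-\tfrac{n-2}2).\]
By concavity of partial sums, it suffices to compare the largest coordinates, which are equal, and the sums of the two smallest, which satisfy $-(n-2)^2/n\ge-(n-3)$.

We can now verify \eqref{eq:goal}. If $Q\subseteq P_1$, then \eqref{eq:zon} gives
\[\rho^Q+\pi_Q\lambda\in\mathcal Z_{P_1}+t\varpi_1,\]
so $\rho^Q+\pi_Q\lambda\prec\rho^1+t\varpi_1$. The case $Q\subseteq P_r$ follows by applying $w_0$. For any other $Q$, we have $\pi_Q\lambda=0$ and $Q\subseteq P_k$ for some $k\ne1,r$, so \eqref{eq:inner} applies. \qed

\subsection{Proof of Theorem~\ref{thm:example}}
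Here $h_G=52$. The maximum of $\frac12h(L_P,\beta)$ is $6$. It is attained exactly at the four labels
\[\beta=(-p;\ 3-q,-3;\ p;\ 3+q,-3),\qquad p,q\in\{\pm1\},\]
which we call \emph{good}. All other labels in $\Sigma$ are \emph{bad}. The four vectors $\pi_P\beta$ sum to $0$. So by \eqref{eq:half}, $b_P(a)=26+6=32$, and likewise $b_{P'}(a)=32$.

For $P'$, let the two blocks of size $1$ bounce against each other, exchanging the entries $\pm1$ when they meet and when they reach distance $1$. Far away from them, let the two blocks of size $2$ do the same, exchanging the entries $2$ and $4$. This is a bounded template, so $h_{\infty,P'}(a)=32$.

For $P$, we show that every loop spends a proportion of its time, bounded below by a positive constant, in bad labels. The same then holds for all $m\in\cR$, and \eqref{eq:var}, \eqref{eq:half} and \eqref{eq:balance} give $h_{\infty,P}(a)<32$.

Let $x_1\le x_2\le x_3\le x_4$ be the averages of $-H$ over the four blocks of $P$. Put
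\[y=\tfrac12(x_3-x_1),\qquad z=\tfrac12(x_4-x_2),\qquad c=\tfrac12(x_2+x_4-x_1-x_3).\]
These functions are Lipschitz. On good pieces, $y'=p$, $z'=q/2$ and $c'=0$. The differences $x_2-x_1$, $x_3-x_2$ and $x_4-x_3$ equal $c+y-z$, $y+z-c$ and $c+z-y$. So at all times
\begin{equation}\label{eq:strip}
|y-c|\le z.
\end{equation}
On good pieces these three differences also equal $\psi_1(H)$, $\psi_3(H)$ and $\psi_4(H)$.

While $\psi_l(H)>0$, a move can only increase the order statistics of the first $l$ entries of $\beta$. Consider two consecutive good pieces, separated by bad time $\epsilon\ge0$.
\begin{itemize}
\item If $q$ changes from $-1$ to $1$, the largest of the first three entries decreases, and so does the largest of the first four. So $\psi_3(H)$ and $\psi_4(H)$ each vanish at some time in between. Hence $z=O(\epsilon)$ at the start of the second piece.
\item If $p$ changes from $-1$ to $1$, the first entry decreases, and so does the median of the first three. So $\psi_1(H)$ and $\psi_3(H)$ each vanish in between. Hence $z=c+O(\epsilon)$ at the start of the second piece.
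\end{itemize}

Let $J=[t_0,t_1]$ be spanned by a maximal sequence of consecutive good pieces with $q=1$. Let $\epsilon$ be the bad time in $J$ plus the bad time immediately before it. Then $z(t_0)=O(\epsilon)$; this also holds if $J$ starts with the first good piece, since the loop starts at $0$. So on $J$,
\[z(t)=\tfrac12(t-t_0)+O(\epsilon),\qquad c(t)=c(t_0)+O(\epsilon).\]
It follows that all changes of $p$ from $-1$ to $1$ in $J$ occur in one window of length $O(\epsilon)$. On either side of this window, $p$ changes at most once. Thus $J$ is a union of at most five intervals: the window, and intervals $[s,s']$ on whose good pieces $p$ is constant.

On an interval of the latter kind, $|y(s')-y(s)|=s'-s+O(\epsilon)$. By \eqref{eq:strip},
\[s'-s\le z(s)+z(s')+O(\epsilon)=(s-t_0)+\tfrac12(s'-s)+O(\epsilon).\]
Hence $s'-s\le2(s-t_0)+O(\epsilon)$. Going through the five intervals in order, we find that $J$ has length $O(\epsilon)$.

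Summing over $J$, the good time with $q=1$ is at most a constant times the total bad time. Since $z$ returns to $0$, the same is true of the good time with $q=-1$. This completes the proof. \qed

\end{document}
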